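\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\X}{{\bf X}}
\newcommand{\Y}{{\bf Y}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\M}{{\bf M}}
\newcommand{\W}{{\bf W}}
\newcommand{\Rem}{{\bf R}}
\newcommand{\Ori}{{\bf S}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Row}{{\rm row}}
\newcommand{\Var}{{\rm Var}}

\title{The spectral gap of random factors of arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be any graph on $n$ vertices, and let $\X$ be the adjacency matrix of a uniformly random spanning subgraph of $\Gamma$ with any prescribed degrees. We show that $\|\X-\E\X\|\leq C(\sigma+\sqrt{\ln n})$ with probability at least $1-\frac1n$. Here $C$ is universal, and $\sigma^2$, the largest row sum of the variances of the entries, is at most the maximal prescribed degree. Thus the optimal bound for independent edges survives arbitrary degree prescriptions. It also holds for weighted models and for random orientations. As consequences, we estimate the second eigenvalue of a random $d$-regular subgraph of an expander, and we show that all links of a uniformly random $d$-regular two-dimensional complex have second eigenvalue $O(\sqrt d)$ whenever $d\geq\ln n$. The main tool is a martingale running along random closed trails, which also gives a concentration inequality for linear forms in the same generality.
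\end{abstract}

\section{Introduction}

Let $\Gamma$ be a simple graph on $[n]=\{1,\dots,n\}$, $n\geq3$, which we call the {\it host}. Given ${\bf d}=(d_1,\dots,d_n)$, a {\it ${\bf d}$-factor} of $\Gamma$ is a spanning subgraph in which each vertex $i$ has degree $d_i$. If all $d_i$ equal $d$, we speak of a $d$-factor. A uniformly random $d$-factor of the complete graph is the random regular graph, and random factors of complete bipartite graphs are random $0$-$1$ matrices with fixed row and column sums. Other hosts appear as soon as one conditions these models on the presence or absence of some edges.

For a regular graph $G$, let $\lambda(G)$ be the norm of its adjacency matrix on the orthogonal complement of the vector of ones $\one$. For the random regular graph of fixed degree, Friedman \cite{Friedman} proved that $\lambda=2\sqrt{d-1}+o(1)$ with high probability, and Huang, McKenzie and Yau \cite{HMY} found the fluctuations. For growing degrees, the method of Kahn and Szemer\'edi \cite{FKS} led to the bound $\lambda=O(\sqrt d)$ for $d=o(\sqrt n)$ in \cite{BFSU} and for $d=O(n^{2/3})$ in \cite{CGJ}. Tikhomirov and Youssef \cite{TY} covered all remaining $d\leq n/2$, as well as directed graphs whose degrees deviate from $d$ by about $\sqrt d$. Biregular graphs were treated in \cite{Zhu}. The asymptotic value $2\sqrt{d(1-d/n)}$ conjectured by Vu \cite{Vu} has since been confirmed for degrees above a power of $\ln n$ \cite{BHKY,Sarid,He}.

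These results concern complete or complete bipartite hosts and restricted degree sequences. Much less is known in general. Barvinok \cite{Barvinok} compares $0$-$1$ matrices with arbitrary margins to matrices with independent entries, but at a cost of $e^{O(n\ln n)}$ in probability, which is too large for the optimal spectral bound. The recent proofs of rapid mixing of the switch chain \cite{FQW,OpenAI} allow all degree sequences, but they rely on a complete host and do not address the spectrum of the graph. A general host may have no short cycles, hence no local switchings, and distant edges of its random factor may be perfectly correlated.

We show that the optimal spectral bound needs no assumption on the host or on the degrees. To state it, define a {\it ${\bf d}$-orientation} of $\Gamma$ as an orientation of its edges with out-degrees $d_i$. The adjacency matrix $X$ of a ${\bf d}$-factor or of a ${\bf d}$-orientation is a $0$-$1$ matrix with row sums $d_i$. Fix positive weights $w_{ij}$, and choose a ${\bf d}$-factor, or else a ${\bf d}$-orientation, with probability proportional to $\prod_{i,j}w_{ij}^{X_{ij}}$. We call the resulting random matrix $\X$ {\it degree-constrained}. Equal weights give the uniform model. Here and below, the set from which we sample is assumed to be non-empty, and $\circ$ is the entrywise product.

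\begin{thmA}
There is a universal constant $C>0$ with the following property. Let $\X$ be a degree-constrained $n\times n$ matrix, let $B$ be a real symmetric matrix, and set
$$\sigma^2:=\max_{i\leq n}\sum_{j=1}^nB_{ij}^2\,\Var(\X_{ij}).$$
Then for every $m\geq1$, with probability at least $1-n^{-m}$,
$$\|B\circ(\X-\E\X)\|\leq C\Big(\sigma+\max_{i,j}|B_{ij}|\sqrt{m\ln n}\Big).$$
\end{thmA}

Up to the constant, this is the bound of Bandeira and van Handel \cite{BvH} for independent entries. If all $B_{ij}=1$, then $\sigma^2\leq\max_id_i$, and the theorem gives the correct order of $\|\X-\E\X\|$ whenever $\sigma^2\geq\ln n$. The logarithmic term cannot be dropped, and the constant $2$ of Vu's conjecture fails in this generality; see Remarks~\ref{r: sharp} and~\ref{r: two}.

In general there is no formula for $\E\X$. For regular hosts it can often be identified, and we obtain the following estimate of the spectral gap.

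\begin{thmB}
Let $\Gamma$ be a $D$-regular graph on $n$ vertices with adjacency matrix $A$, and let $\ln n\leq d\leq D/2$. Let ${\bf G}$ be a random $d$-factor of $\Gamma$ with adjacency matrix $\X$. Assume one of the following:
\begin{itemize}
\item[(i)] ${\bf G}$ is uniform, and either $\Gamma$ is edge-transitive or $d=D/2$;
\item[(ii)] ${\bf G}$ is uniform, and $\lambda(\Gamma)+2d\leq(1-\gamma)D$ for some $\gamma\in(0,1)$ with $D\geq\gamma^{-2}\ln^{3/2}n$;
\item[(iii)] ${\bf G}$ is the first class of a uniformly random ordered partition of the edges of $\Gamma$ into $d$-factors.
\end{itemize}
Then for every $m\geq1$, with probability at least $1-n^{-m}$,
$$\Big|\lambda({\bf G})-\frac dD\lambda(\Gamma)\Big|\leq\Big\|\X-\frac dDA\Big\|\leq C\sqrt{md},$$
where $C$ is a universal constant.
\end{thmB}

Complete and complete bipartite hosts in case (i) give Theorems~A and~B of \cite{TY}. Degree-preserving spectral approximations of a graph have been constructed algorithmically, by keeping alternate edges of short cycles \cite{Chu}. Theorem~B concerns the uniform distribution instead.

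Since we need no information about the host, we can also treat hosts which are themselves random and poorly understood. A {\it $d$-regular triple system} on $[n]$ is a set of three-element subsets covering every pair exactly $d$ times. Equivalently, it is a $d$-regular two-dimensional complex with complete one-skeleton. The {\it link} of a vertex $i$ is the $d$-regular graph on $[n]\setminus\{i\}$ formed by the pairs which make a triple with $i$. Expansion has been studied for unions of independent Steiner systems \cite{LLR}, the analogue of the permutation model of regular graphs. To our knowledge, the next result is the first bound of the optimal order for the uniform model.

\begin{thmC}
Let $d\geq\ln n$, and let ${\bf T}$ be uniformly distributed on the $d$-regular triple systems on $[n]$. For every $m\geq1$, with probability at least $1-n^{-m}$, every link $L$ of ${\bf T}$ satisfies $\lambda(L)\leq C\sqrt{md}$, where $C$ is universal. On this event, all non-trivial eigenvalues of the Laplacian on edges are $d+O(\sqrt{md})$: for every skew-symmetric matrix $\omega$ with zero row sums,
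$$\Big|\sum_{\{i,j,k\}\in{\bf T}}(\omega_{ij}+\omega_{jk}+\omega_{ki})^2-d\sum_{i<j}\omega_{ij}^2\Big|\leq2C\sqrt{md}\sum_{i<j}\omega_{ij}^2.$$
\end{thmC}

The main tool of \cite{TY} is a concentration inequality for linear forms $\langle Q,\X\rangle:=\sum_{i,j}Q_{ij}\X_{ij}$, valid beyond a certain {\it shift}. It is proved row by row, and the authors suggest that a single martingale for the whole matrix should exist. We construct such a martingale. For an $n\times n$ matrix $Q$, not necessarily symmetric, put
$$\|Q\|_\infty:=\max_{i,j}|Q_{ij}|,\qquad\Delta(Q):=\sum_{i=1}^n\max_{j\leq n}|Q_{ij}|.$$

\begin{thmD}
Let $\X$ be degree-constrained, let $Q$ be a real $n\times n$ matrix, and set $v(Q):=\sum_{i,j}Q_{ij}^2\Var(\X_{ij})$. Then for all $t>0$,
$$\Prob\big\{|\langle Q,\X-\E\X\rangle|\geq8\Delta(Q)+t\big\}\leq2\exp\Big(-c\min\Big(\frac{t^2}{v(Q)},\frac t{\|Q\|_\infty}\Big)\Big),$$
where $c>0$ is a universal constant.
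\end{thmD}

For coefficients of order one our shift is $O(n)$, compared with $O(n\sqrt d)$ in \cite{TY}. On the other hand, our tail is of Bernstein type, while theirs is of Bennett type. For general hosts the shift cannot be removed.

\medskip

Let us outline the proof. The difference of two independent copies of $\X$ is supported on a graph $H$. Given the sum of the copies, it is a uniformly random assignment of signs to the edges of $H$ with zero row sums. Our central statement, Theorem~\ref{th: decomposition}, says that for {\it every} $H$ this random matrix is the sum of a subgaussian matrix and a matrix whose rows have $\ell_1$-norm at most $4$. The second summand absorbs all long-range dependence, and its spectral norm is bounded deterministically. No splitting into light and heavy couples is needed. The proof of the decomposition has two parts.

{\bf The trail martingale.} In Section~\ref{s: martingale} we orient a graph by walking along it, leaving each vertex by a random unused edge. The centered choices of the walk form a martingale with uniformly bounded variance. This is not the Doob martingale of the orientation. Nevertheless, its conditional expectation given the orientation reproduces the orientation, except for an averaged error of two edges per vertex.

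{\bf Splitting the vertices.} The orientation produced by the walk is not uniform. In Section~\ref{s: splitting} we show that the uniform measure on signs is an exact mixture of such orientations, on graphs obtained from $H$ by splitting each vertex in two.

Theorems~A and~D are deduced in Section~\ref{s: symmetrization}, and Theorems~B and~C in Section~\ref{s: regular}. Decomposing a symmetric difference into alternating trails by pairing edges at each vertex is a classical device, used for canonical paths in \cite{KTV,CDG}. The relation between pairings and Eulerian orientations is also well known; see \cite{IMZ}. Our contribution is the martingale and the splitting.

\section{Notation and Preliminaries}

The letters $C,c$ denote positive universal constants which may change from line to line. We write $\|\cdot\|$ for the Euclidean norm of a vector and the spectral norm of a matrix, and $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm. For a random matrix $\Z$ we set $\|\Z\|_{L_q}:=(\E\|\Z\|^q)^{1/q}$. By Markov's inequality,
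\begin{equation}\label{eq: markov}
\Prob\{\|\Z\|>e\|\Z\|_{L_q}\}\leq e^{-q}.
\end{equation}
A graph $H$ is identified with its adjacency matrix. A matrix is {\it supported on $H$} if it vanishes wherever $H$ does, and it is a {\it sign matrix on $H$} if, in addition, its other entries are $\pm1$. Row $u$ of such a matrix is viewed as a vector indexed by the edges at $u$. The indicators of a set of edges $U$ and of an edge $e$ are denoted by $\one_U$ and $\one_e$.

\subsection{Subgaussian matrices}

We call a random matrix $\M$ {\it subgaussian} if
$$\E e^{\langle Q,\M\rangle}\leq e^{72\|Q\|_{HS}^2}\quad\mbox{for all real matrices }Q.$$
This property is preserved under mixtures and, by Jensen's inequality, under conditional expectations.

We use two external results. Let ${\bf g}$ be an $n\times n$ matrix with independent standard Gaussian entries. The first is Talagrand's comparison theorem \cite[Theorems~2.2.27 and~2.4.1]{Talagrand}: if $\M$ is subgaussian and $T=-T$ is a bounded set of matrices, then for all $s\geq0$,
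\begin{equation}\label{eq: talagrand}
\Prob\Big\{\sup_{Q\in T}\langle Q,\M\rangle>C\,\E\sup_{Q\in T}\langle Q,{\bf g}\rangle+Cs\sup_{Q\in T}\|Q\|_{HS}\Big\}\leq2e^{-s^2}.
\end{equation}
The second is \cite[Theorem~3.1]{BvH}: for every symmetric matrix $B$,
\begin{equation}\label{eq: bvh}
\E\|B\circ{\bf g}\|\leq C\big(\rho(B)+\|B\|_\infty\sqrt{\ln n}\big),\qquad\rho(B):=\max_{i\leq n}\|\Row_i(B)\|.
\end{equation}

\begin{lemma}\label{l: subgaussian norm}
Let $\M$ be a subgaussian $n\times n$ matrix supported on $H$, and let $B$ be symmetric with $\|B\|_\infty\leq1$. Then $\|B\circ\M\|_{L_q}\leq C(\rho(B\circ H)+\sqrt q)$ for all $q\geq\ln n$.
\end{lemma}
\begin{proof}
Take $T:=\{B\circ H\circ xy^t:\|x\|,\|y\|\leq1\}$. The three suprema in \eqref{eq: talagrand} are, respectively, $\|B\circ\M\|$, $\|B\circ H\circ{\bf g}\|$, and at most $1$. Apply \eqref{eq: bvh} and integrate the tail.
\end{proof}

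\subsection{Pairings and closed trails}\label{s: pairings}

Let $H$ be a graph with all degrees even. A {\it pairing} $\pi=(\pi_u)$ consists of a partition $\pi_u$ of the edges at $u$ into pairs, for each vertex $u$. Following the pairs decomposes the edges of $H$ into closed {\it trails}, that is, closed walks without repeated edges. Denote their number by $c(\pi)$.

Each trail has two directions. We encode a choice of directions by the sign matrix $S$ on $H$ with $S_{uv}=1$ if and only if $uv$ is traversed from $u$ to $v$. The matrices arising in this way are exactly the skew-symmetric sign matrices on $H$ such that
\begin{equation}\label{eq: compatible}
S_{uv}=-S_{uw}\quad\mbox{whenever $uv$ and $uw$ are paired at $u$.}
\end{equation}
Choose $\pi$ uniformly, and direct its trails by independent fair coins. We call the resulting matrix $\Ori$ the {\it trail orientation} of $H$. Equivalently, each couple $(\pi,S)$ satisfying \eqref{eq: compatible} has probability proportional to $2^{-c(\pi)}$.

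\section{A martingale along random trails}\label{s: martingale}

This section is devoted to the following statement.

\begin{prop}\label{p: trail}
Let $\Ori$ be the trail orientation of a graph $H$ with even degrees. Then $\Ori=\M+\Rem$, where $\M$ and $\Rem$ are functions of $\Ori$ supported on $H$, the matrix $\M$ is subgaussian, $\|\Rem\|_\infty\leq1$, and every row of $\Rem$ has $\ell_1$-norm at most $2$.
\end{prop}

\subsection{Construction of the martingale}

Fix a linear order on the edges. We reveal $(\pi,\Ori)$ by walking. Take the smallest edge not yet traversed, reveal its direction, and traverse it. Each arrival at a vertex $u$ is called a {\it visit} to $u$. At a visit we reveal the partner in $\pi_u$ of the edge of arrival. If this partner is the first edge of the current trail, the trail is complete and we start the next one. Otherwise we leave $u$ along the partner.

A vertex $u$ of degree $2k$ is visited $k$ times. At the $j$-th visit, let $U_{u,j}$ be the set of edges at $u$, other than the edge of arrival, which are not in the previously revealed pairs of $\pi_u$. Let $e_{u,j}\in U_{u,j}$ be the partner revealed at this visit. Then
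$$|U_{u,j}|=2(k-j)+1.$$
The matchings $\pi_v$ are independent and uniform, so $e_{u,j}$ is uniform on $U_{u,j}$ given everything revealed before it.

Let $J_u$ be the number of visits to $u$ made by the first trail which passes through $u$. Whether $j\leq J_u$ is known at the beginning of the $j$-th visit. For $k\geq2$, put
$$\beta_k:=\frac1{k-1}\sum_{j=1}^k(k-j)\prod_{i=1}^{j-1}\frac{2(k-i)}{2(k-i)+1}.$$
Since $\frac{2r}{2r+1}\geq\frac r{r+1}$, the product is at least $(k-j+1)/k$, whence
\begin{equation}\label{eq: beta}
\beta_k\geq\frac1{k(k-1)}\sum_{r=0}^{k-1}r(r+1)=\frac{k+1}3.
\end{equation}
Define a random matrix $\W$ supported on $H$ by
$$\Row_u(\W):=\frac1{\beta_k}\sum_{j=1}^{J_u}\xi_{u,j},\qquad\xi_{u,j}:=|U_{u,j}|\,\one_{e_{u,j}}-\one_{U_{u,j}},$$
if $u$ has degree $2k\geq4$. All other rows are zero.

\begin{lemma}\label{l: W subgaussian}
The matrix $\W$ is subgaussian.
\end{lemma}
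\begin{proof}
Assume first that $\|Q\|_\infty\leq1/12$. Listed in the order of visits, the variables
$$\eta_{u,j}:=\beta_k^{-1}\,\one_{\{j\leq J_u\}}\,\langle\Row_u(Q),\xi_{u,j}\rangle$$
are martingale differences with sum $\langle Q,\W\rangle$. By \eqref{eq: beta}, we have $|\eta_{u,j}|\leq12\|Q\|_\infty\leq1$. The conditional variance of $\eta_{u,j}$ is at most
$$v_{u,j}:=\beta_k^{-2}\,(2(k-j)+1)\,\|\Row_u(Q)\|^2.$$
These bounds are predictable, and their total is deterministic, with
$$\sum_{j=1}^kv_{u,j}=\frac{k^2}{\beta_k^2}\|\Row_u(Q)\|^2\leq9\|\Row_u(Q)\|^2.$$
As $e^y\leq1+y+y^2$ for $|y|\leq1$, the running product of the factors $e^{\eta_{u,j}-v_{u,j}}$ is a supermartingale. Hence $\E e^{\langle Q,\W\rangle}\leq e^{9\|Q\|_{HS}^2}$.

For general $Q$, write $Q=Q'+Q''$, where $Q''$ contains the entries exceeding $1/12$ in absolute value. An edge is chosen at $u$ at most once, so every coordinate of $\sum_{j\leq J_u}\xi_{u,j}$ lies in $[-k,2k]$. Thus $\|\W\|_\infty\leq6$, and
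$$\langle Q'',\W\rangle\leq6\sum_{u,v}|Q''_{uv}|\leq72\|Q''\|_{HS}^2.$$
It remains to apply the first case to $Q'$.
\end{proof}

\subsection{The martingale recovers the orientation}

At a visit to $u$, the walk is equally likely to choose either end of an unexplored excursion from $u$. Once the orientation is known, the outgoing end has twice that probability, and the incoming end has none. This is the reason for the next identity.

\begin{lemma}\label{l: projection}
Let $u$ have degree $2k\geq2$, and let $\mathcal F_u$ be the $\sigma$-algebra generated by $\Ori$ and all $\pi_v$, $v\neq u$. Then $\E[\Row_u(\W)\mid\mathcal F_u]$ is obtained from $\Row_u(\Ori)$ by replacing two entries with zeros.
\end{lemma}
\begin{proof}
For $k=1$ this is clear, so let $k\geq2$ and condition on $\mathcal F_u$. The matchings $\pi_v$, $v\neq u$, decompose the edges into closed trails avoiding $u$ and $k$ {\it excursions}, which are trails from $u$ to $u$ with no interior passage through $u$. Each excursion is directed by $\Ori$. Number them so that excursion $1$ contains the smallest edge of their union. If excursion $r$ leaves $u$ along $a_r$ and returns along $b_r$, then
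$$\Row_u(\Ori)=\sum_{r=1}^k(\one_{a_r}-\one_{b_r}).$$
The matching $\pi_u$ pairs $b_r$ with $a_{\varphi(r)}$ for some permutation $\varphi$ of $[k]$. Every permutation is possible, and the trails through $u$ correspond to its cycles. By Sub-section~\ref{s: pairings}, the conditional probability of $\varphi$ is proportional to $2^{-{\rm cyc}(\varphi)}$, where ${\rm cyc}$ is the number of cycles.

The first trail through $u$ starts on excursion $1$. Hence $J_u$ is the length of the cycle of $\varphi$ containing $1$. For $j\leq J_u$, set $I_j:=[k]\setminus\{1,\varphi(1),\dots,\varphi^{j-1}(1)\}$. Then
$$U_{u,j}=\{a_1\}\cup\{a_r,b_r:\,r\in I_j\},\qquad e_{u,j}=a_{\varphi^j(1)}.$$

Condition further on $\varphi(1),\dots,\varphi^{j-1}(1)$, none of which equals $1$. Let $z$ be the sum of $2^{-{\rm cyc}}$ over all permutations of $k-j$ points. The remaining choices of $\varphi$ with $\varphi^j(1)=1$ have total weight $z/2$. For each $r\in I_j$, those with $\varphi^j(1)=r$ have total weight $z$, as one sees by contracting the path $1,\varphi(1),\dots,r$ to a point. Thus $e_{u,j}=a_1$ with probability $1/|U_{u,j}|$, and $e_{u,j}=a_r$ with probability $2/|U_{u,j}|$ for each $r\in I_j$. The conditional mean of $\xi_{u,j}$ is therefore
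$$\sum_{r\in I_j}(\one_{a_r}-\one_{b_r}).$$

The same probabilities, together with the symmetry among the labels $2,\dots,k$, give for each $r\geq2$
$$\Prob\{j\leq J_u,\ r\in I_j\mid\mathcal F_u\}=\frac{k-j}{k-1}\prod_{i=1}^{j-1}\frac{2(k-i)}{2(k-i)+1}.$$
The sum of these quantities over $j$ is $\beta_k$. We conclude that
$$\E[\Row_u(\W)\mid\mathcal F_u]=\sum_{r=2}^k(\one_{a_r}-\one_{b_r}),$$
as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p: trail}]
Set $\M:=\E[\W\mid\Ori]$ and $\Rem:=\Ori-\M$. The matrix $\M$ is subgaussian by Lemma~\ref{l: W subgaussian}. By Lemma~\ref{l: projection}, each non-zero row of $\Rem$ is an average of vectors of the form $\one_a-\one_b$.
\end{proof}

\section{Splitting the vertices}\label{s: splitting}

Fix $\varepsilon\in\{1,-1\}$. A {\it balanced signing} of a graph $H$ is a sign matrix $Y$ on $H$ with $Y^t=\varepsilon Y$ and zero row sums. The case $\varepsilon=1$ will be used for factors, and the case $\varepsilon=-1$ for orientations.

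\begin{theorem}\label{th: decomposition}
Let $H$ be any graph which has a balanced signing, and let $\Y$ be uniformly distributed on its balanced signings. Then $\Y=\M+\Rem$, where $\M$ and $\Rem$ are functions of $\Y$ supported on $H$, the matrix $\M$ is subgaussian, $\|\Rem\|_\infty\leq1$, and every row of $\Rem$ has $\ell_1$-norm at most $4$.
\end{theorem}
\begin{proof}
Consider all triples $(Y,\pi,\tau)$, where $\pi$ is a pairing of $H$, and $Y,\tau$ are sign matrices on $H$ with $Y^t=\varepsilon Y$ and $\tau^t=-\varepsilon\tau$, such that
\begin{equation}\label{eq: triple}
Y_{uv}=-Y_{uw}\quad\mbox{and}\quad\tau_{uv}=\tau_{uw}\quad\mbox{whenever $uv,uw$ are paired at $u$.}
\end{equation}
The first condition forces $Y$ to be balanced. Choose a triple with probability proportional to $2^{-c(\pi)}$.

We claim that $Y$ is then uniform. Along a closed trail $v_0v_1v_2\dots$, condition \eqref{eq: triple} reads
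$$Y_{v_iv_{i+1}}=-\varepsilon Y_{v_{i-1}v_i},\qquad\tau_{v_iv_{i+1}}=-\varepsilon\tau_{v_{i-1}v_i}.$$
The two recurrences coincide. So if $(Y,\pi)$ satisfies the first condition, there are exactly two choices of $\tau$ on each trail, and their total weight is $2^{c(\pi)}2^{-c(\pi)}=1$. Every balanced $Y$ satisfies the first condition for exactly $\prod_u(\deg(u)/2)!$ pairings. This proves the claim, and we may take $\Y$ to be the first component of the triple.

Now condition on $\tau$. Define a graph $H_\tau$ with vertices $(u,\pm1)$ by replacing each edge $uv$ of $H$ with an edge between $(u,\tau_{uv})$ and $(v,\tau_{vu})$. We identify matrices supported on $H_\tau$ with matrices supported on $H$, so that row $u$ is the concatenation of rows $(u,1)$ and $(u,-1)$. The second condition in \eqref{eq: triple} says precisely that $\pi$ is a pairing of $H_\tau$. Given this, the first says that the skew-symmetric matrix $\tau\circ Y$ satisfies \eqref{eq: compatible}. The number of trails is the same in $H$ and $H_\tau$. Hence, given $\tau$, the matrix $\tau\circ\Y$ is the trail orientation of $H_\tau$.

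Write $\tau\circ\Y=\M_\tau+\Rem_\tau$ as in Proposition~\ref{p: trail}, and set
$$\M:=\E[\tau\circ\M_\tau\mid\Y],\qquad\Rem:=\E[\tau\circ\Rem_\tau\mid\Y].$$
Then $\Y=\M+\Rem$. The matrix $\tau\circ\M_\tau$ is subgaussian given $\tau$, so $\M$ is subgaussian. The bounds on $\Rem$ hold because each row for $H$ consists of two rows for $H_\tau$.
\end{proof}

\begin{cor}\label{c: signing}
Let $\Y$ be a uniform balanced signing of a graph $H$ on $[n]$.
\begin{itemize}
\item[(a)] For every $Q$, we have $\E e^{\langle Q,\Y\rangle}\leq\exp\big(72\|Q\circ H\|_{HS}^2+4\Delta(Q)\big)$.
\item[(b)] For every symmetric $B$ with $\|B\|_\infty\leq1$ and every $q\geq\ln n$,
$$\|B\circ\Y\|_{L_q}\leq C\big(\rho(B\circ H)+\sqrt q\big).$$
\end{itemize}
\end{cor}
\begin{proof}
Part (a) follows from $\langle Q,\Rem\rangle\leq4\Delta(Q)$. For (b), the Cauchy--Schwarz inequality gives, for every vector $y$,
$$\|(B\circ\Rem)y\|^2\leq\sum_u\Big(\sum_v\Rem_{uv}^2\Big)\Big(\sum_vB_{uv}^2H_{uv}y_v^2\Big)\leq4\rho(B\circ H)^2\|y\|^2.$$
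The matrix $B\circ\M$ is handled by Lemma~\ref{l: subgaussian norm}.
\end{proof}

\section{Symmetrization}\label{s: symmetrization}

In this section $\X$ is degree-constrained, $\X'$ is an independent copy of $\X$, and ${\bf H}$ is the graph of all pairs $ij$ with $\X_{ij}+\X'_{ij}=1$.

\begin{lemma}\label{l: two copies}
Given $\X+\X'$, the matrix $\X-\X'$ is a uniform balanced signing of ${\bf H}$, with $\varepsilon=1$ for factors and $\varepsilon=-1$ for orientations.
\end{lemma}
\begin{proof}
Fix a value $K$ of the sum. The map $Y\mapsto\big(\frac{K+Y}2,\frac{K-Y}2\big)$ is a bijection from the balanced signings of ${\bf H}$ onto the pairs of ${\bf d}$-factors (or ${\bf d}$-orientations) with sum $K$. All these pairs have the same weight $\prod_{i,j}w_{ij}^{K_{ij}}$.
\end{proof}

Let $\Z_{ij}:=\X_{ij}$ if $\E\X_{ij}\leq1/2$, and $\Z_{ij}:=1-\X_{ij}$ otherwise. Define $\Z'$ from $\X'$ in the same way. Then
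\begin{equation}\label{eq: Z}
{\bf H}_{ij}\leq\Z_{ij}+\Z'_{ij},\qquad\Var(\X_{ij})\leq\E\Z_{ij}\leq2\Var(\X_{ij}).
\end{equation}
Passing from $\X-\X'$ to $\Z-\Z'$, or from $\X-\E\X$ to $\Z-\E\Z$, changes the signs of a fixed set of entries. Such a change in $Q$ does not affect $v(Q)$, $\Delta(Q)$ or $\|Q\|_\infty$.

\begin{proof}[Proof of Theorem~D]
Let $\Theta$ be any matrix. Lemma~\ref{l: two copies}, Corollary~\ref{c: signing}(a) and \eqref{eq: Z} imply
$$\E\exp\big(\langle\Theta,\Z-\Z'\rangle-72\langle\Theta\circ\Theta,\Z+\Z'\rangle\big)\leq e^{4\Delta(\Theta)}.$$
By Jensen's inequality we may replace $\Z'$ with its mean. Rearranging and using \eqref{eq: Z}, we get
$$\E\exp\langle\Theta-72\,\Theta\circ\Theta,\ \Z-\E\Z\rangle\leq\exp\big(288\,v(\Theta)+4\Delta(\Theta)\big).$$
If $|x|\leq1/288$, the equation $\theta-72\theta^2=x$ has the solution $\theta=2x/(1+\sqrt{1-288x})$, which satisfies $|\theta|\leq2|x|$. Solving it entrywise, we obtain
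\begin{equation}\label{eq: mgf}
\E e^{\langle Q,\Z-\E\Z\rangle}\leq\exp\big(1152\,v(Q)+8\Delta(Q)\big)\quad\mbox{whenever }\|Q\|_\infty\leq\tfrac1{288}.
\end{equation}
The same holds with $\X$ in place of $\Z$. For arbitrary $Q$, apply this to $\pm sQ$ with $0\leq s\leq1/(288\|Q\|_\infty)$. The probability in the theorem is then at most $2\exp(1152s^2v(Q)-st)$, and we optimize over $s$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We may assume that $\|B\|_\infty=1$. Put $q:=m\ln n$ and $V_i:=\sum_jB_{ij}^2\Z_{ij}$. Let $Q$ have entries $B_{ij}^2/288$ in row $i$ and zeros elsewhere. Then $\Delta(Q)\leq1/288$ and $v(Q)\leq\sigma^2/288^2$. Since $\E V_i\leq2\sigma^2$, inequality \eqref{eq: mgf} gives
$$\E e^{V_i/288}\leq e^{(6\sigma^2+8)/288}.$$
Hence $\max_iV_i\leq6\sigma^2+8+288(\ln n+s)$ with probability at least $1-e^{-s}$, for every $s\geq0$. By \eqref{eq: Z}, the variable $\rho(B\circ{\bf H})^2$ is at most the sum of two copies of $\max_iV_i$. Therefore
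$$\big(\E\rho(B\circ{\bf H})^q\big)^{1/q}\leq C(\sigma+\sqrt q).$$
Now Jensen's inequality, Lemma~\ref{l: two copies} and Corollary~\ref{c: signing}(b) yield
$$\|B\circ(\X-\E\X)\|_{L_q}\leq\|B\circ(\X-\X')\|_{L_q}\leq C(\sigma+\sqrt q),$$
and \eqref{eq: markov} completes the proof.
\end{proof}

In the following remarks, all $B_{ij}$ equal $1$.

\begin{Remark}\label{r: sharp}
Each term in Theorems~A and~D is needed.

For the row $i$ which attains $\sigma^2$, we have $\|\X-\E\X\|^2\geq V_i/4$ and $\E V_i\geq\sigma^2$. If $\sigma^2\geq32$, Theorem~D therefore gives $\|\X-\E\X\|\geq\sigma/4$ with probability at least $1-2e^{-c\sigma^2}$.

Next, take a uniform $d$-factor of $2^{5d^2}$ disjoint copies of $K_{2d,2d}$, with $d\to\infty$. With high probability its restriction to some copy consists of two disjoint graphs $K_{d,d}$. Then $\|\X-\E\X\|\geq d\geq c\sqrt{\ln n}$, whereas $\sigma^2=d/2$.

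Finally, take a uniform $1$-factor of an even cycle, and let $Q$ be symmetric with alternating signs along the cycle. Then $|\langle Q,\X-\E\X\rangle|=\Delta(Q)=n$, whereas $v(Q)=n/2$.
\end{Remark}

\begin{Remark}\label{r: two}
The bound $(2+o(1))\sigma$ fails for general hosts, even when $\sigma^2\gg\ln n$. Let $r$ be even, and start with one active vertex. In each of $\ell$ rounds, give every active vertex $h$ a new twin $h'$, join both to $r$ new vertices, and declare only the latter active. Let $A$ be the adjacency matrix of this host, and prescribe half of the degree at each vertex.

In the uniform model $\E\X=A/2$, and $2\X-A$ is a balanced signing. By induction from the last round, each common neighbor of $h$ and $h'$ is joined to them with opposite signs. So each block $K_{2,r}$ carries a sign pattern of rank one. Since the blocks form a tree, $2\X-A$ is conjugate to $A$ by a diagonal matrix of signs.

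Consider vectors which are constant on the active vertices, and on the twins, of each round. On these vectors $A/\sqrt r$ acts as the adjacency matrix of a path of length $\ell$ with a pendant edge at every vertex but the first. Its norm tends to $1+\sqrt2$ as $\ell\to\infty$. Since $\sigma^2=(r+2)/4$, we get $\|\X-\E\X\|\geq2.4\,\sigma$ for a large fixed $\ell$ and all large $r$.
\end{Remark}

\section{The regular setting}\label{s: regular}

\subsection{Factors of regular graphs}

To identify the mean in an expander, we switch along long alternating walks. This is a known technique for edge probabilities in pseudorandom hosts \cite{GIM,KRRS}. We prove the version that we need.

\begin{lemma}\label{l: mean}
Let $\Gamma$ be $D$-regular with adjacency matrix $A$, let $d\geq1$, and assume that $\lambda(\Gamma)+2d\leq(1-\gamma)D$ for some $\gamma\in(0,1)$. Then the uniform $d$-factor satisfies
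$$\Big\|\E\X-\frac dDA\Big\|\leq\frac{C\ln^2n}{\gamma^2D}.$$
\end{lemma}
\begin{proof}
Put $d':=D-d\geq D/2$, $k:=\lceil3\gamma^{-1}\ln n\rceil$ and $\delta:=k^2/(dd')\geq n^{-2}$. We have to bound the norm by $C\delta d$. It is at most $2d$, so we may assume that $\delta$ is below a small universal constant.

Fix an edge $e_0$ of $\Gamma$ with a direction, and a $d$-factor $X$. Color the edges of $X$ red and the other edges of $\Gamma$ blue. The matrices $X/d$ and $(A-X)/d'$ are symmetric and doubly stochastic. Their norms on $\one^\perp$ are at most $1$ and $(\lambda(\Gamma)+d)/d'\leq1-\gamma$, respectively. Hence all entries of an alternating product of at least $2k$ such factors lie in the interval
\begin{equation}\label{eq: mixing}
\big[(1-n^{-2})/n,\ (1+n^{-2})/n\big].
\end{equation}
Consider closed walks $e_0,e_1,\dots,e_{6k+1}$ whose edges alternate in color. By \eqref{eq: mixing}, their number is $(1+O(\delta))(dd')^{3k}/n$, multiplied by $d'$ if $e_0$ is red and by $d$ if $e_0$ is blue.

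We claim that only an $O(\delta)$ fraction of these walks repeat an edge. Choose a walk uniformly, and fix indices $s<t$ of equal parity. Split $[6k]$ into three intervals of length $2k$, and delete the edges indexed by an interval which avoids $s$ and $t$. What remains is $e_0$ together with two alternating walks growing from its ends. By \eqref{eq: mixing}, their joint law is at most twice the law of two independent alternating random walks.

For the independent walks, consider whichever of $e_s,e_t$ is further from $e_0$ along its walk. If it is a first step, then the other one is the first step at the opposite end. They cannot coincide, since they would then equal $e_0$, which has the other color. Otherwise, we can expose the other edge before this step and the step preceding it. The preceding step must land on an endpoint of the exposed edge, and this step must select that edge. This has probability at most $2/(dd')$. Summing over $s$ and $t$ proves the claim.

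Exchanging the colors along a walk without repeated edges gives another $d$-factor. This is a bijection between pairs (factor, such a walk) with $e_0$ red and those with $e_0$ blue. If $p$ is the probability that $e_0$ is red, it follows that $pd'=(1+O(\delta))(1-p)d$, that is, $p=(1+O(\delta))d/D$. So every row of the symmetric matrix $\E\X-\frac dDA$ has $\ell_1$-norm $O(\delta d)$, which bounds its spectral norm.
\end{proof}

\begin{proof}[Proof of Theorem~B]
The first inequality is the triangle inequality on $\one^\perp$.

In case (i) we have $\E\X=\frac dDA$, either by edge-transitivity or by the symmetry $X\mapsto A-X$. In case (ii), Lemma~\ref{l: mean} gives $\|\E\X-\frac dDA\|\leq C\sqrt{\ln n}$. In both cases we apply Theorem~A, using $\sigma^2\leq d$ and $\ln n\leq d$.

In case (iii), let $\X_1=\X,\X_2,\dots,\X_r$ be the classes, where $r=D/d$. For $j\neq1$, condition on all classes except $\X_1$ and $\X_j$. Then $\X_1-\X_j$ is a uniform balanced signing of a $2d$-regular graph. With $q:=m\ln n$, Corollary~\ref{c: signing}(b) gives
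$$\Big\|\X_1-\frac dDA\Big\|_{L_q}\leq\frac1r\sum_{j=1}^r\|\X_1-\X_j\|_{L_q}\leq C\sqrt{md}.$$
It remains to use \eqref{eq: markov}.
\end{proof}

\subsection{Triple systems}

\begin{proof}[Proof of Theorem~C]
Let $A_i$ be the adjacency matrix of the link of $i$, extended to an $n\times n$ matrix by zeros in row and column $i$. Since every pair lies in $d$ triples,
\begin{equation}\label{eq: links}
\sum_{j=1}^nA_j=d\,(\one\one^t-I).
\end{equation}
Fix $i\neq j$, and obtain $A_i^*,A_j^*$ from $A_i,A_j$ by replacing rows and columns $i$ and $j$ with zeros. In each case this removes a star with $d$ edges, which has norm $\sqrt d$.

Condition on the triples containing both or neither of $i,j$, and on $A_i^*+A_j^*$. Let $H$ be the graph on which this sum equals $1$. Its degrees are at most $2d$. It remains to assign each edge of $H$ to $i$ or to $j$. The only constraints not yet settled concern the pairs $\{i,u\}$ and $\{j,u\}$ with $u\neq i,j$. They require the degrees of $u$ in $A_i^*$ and in $A_j^*$ both to equal $d-1$ if $\{i,j,u\}\in{\bf T}$, and both to equal $d$ otherwise. The sum of these two degrees is already correct. Hence $A_i^*-A_j^*$ is a uniform balanced signing of $H$.

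With $q:=(m+1)\ln n$, Corollary~\ref{c: signing}(b) now gives $\|A_i-A_j\|_{L_q}\leq C\sqrt{md}$. Averaging over $j$ and using \eqref{eq: links}, we get
$$\Big\|A_i-\frac dn(\one\one^t-I)\Big\|_{L_q}\leq C\sqrt{md}.$$
On $\one^\perp$ the subtracted matrix has norm $d/n\leq1$. The bound for the links follows from \eqref{eq: markov} and a union bound over $i$.

The last assertion follows by Garland's method \cite{Garland}. Write $\omega_i$ for the $i$-th row of $\omega$. Expanding the squares gives
$$\sum_{\{i,j,k\}\in{\bf T}}(\omega_{ij}+\omega_{jk}+\omega_{ki})^2=d\sum_{i<j}\omega_{ij}^2-\sum_{i=1}^n\langle A_i\omega_i,\omega_i\rangle.$$
Each $\omega_i$ vanishes at $i$ and is orthogonal to $\one$, and $\sum_i\|\omega_i\|^2=2\sum_{i<j}\omega_{ij}^2$. So the bound for the links gives the required estimate of the last sum.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BvH} A. S. Bandeira, R. van Handel, Sharp nonasymptotic bounds on the norm of random matrices with independent entries, Ann. Probab. {\bf 44} (2016), 2479--2506.

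\bibitem{Barvinok} A. Barvinok, On the number of matrices and a random matrix with prescribed row and column sums and 0--1 entries, Adv. Math. {\bf 224} (2010), 316--339.

\bibitem{BHKY} R. Bauerschmidt, J. Huang, A. Knowles, H.-T. Yau, Edge rigidity and universality of random regular graphs of intermediate degree, Geom. Funct. Anal. {\bf 30} (2020), 693--769.

\bibitem{BFSU} A. Z. Broder, A. M. Frieze, S. Suen, E. Upfal, Optimal construction of edge-disjoint paths in random graphs, SIAM J. Comput. {\bf 28} (1999), 541--573.

\bibitem{Chu} T. Chu, Y. Gao, R. Peng, S. Sachdeva, S. Sawlani, J. Wang, Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions, Proceedings of FOCS (2018).

\bibitem{CGJ} N. Cook, L. Goldstein, T. Johnson, Size biased couplings and the spectral gap for random regular graphs, Ann. Probab. {\bf 46} (2018), 72--125.

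\bibitem{CDG} C. Cooper, M. Dyer, C. Greenhill, Sampling regular graphs and a peer-to-peer network, Combin. Probab. Comput. {\bf 16} (2007), 557--593.

\bibitem{Friedman} J. Friedman, A proof of Alon's second eigenvalue conjecture and related problems, Mem. Amer. Math. Soc. {\bf 195} (2008), no.~910.

\bibitem{FKS} J. Friedman, J. Kahn, E. Szemer\'edi, On the second eigenvalue of random regular graphs, Proceedings of STOC (1989), 587--598.

\bibitem{FQW} W. Fu, Q. Qin, G. Wang, Spectral gap for the binary fixed-margin swap chain, arXiv:2606.22636.

\bibitem{GIM} P. Gao, M. Isaev, B. D. McKay, Kim--Vu's sandwich conjecture is true for $d\gg\log^4n$, preprint.

\bibitem{Garland} H. Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, Ann. of Math. {\bf 97} (1973), 375--423.

\bibitem{He} Y. He, Spectral gap and edge universality of dense random regular graphs, Comm. Math. Phys. {\bf 405} (2024).

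\bibitem{HMY} J. Huang, T. McKenzie, H.-T. Yau, Ramanujan property and edge universality of random regular graphs, arXiv:2412.20263.

\bibitem{IMZ} M. Isaev, B. D. McKay, R.-R. Zhang, Correlation between residual entropy and spanning tree entropy of ice-type models on graphs, preprint (2024).

\bibitem{KTV} R. Kannan, P. Tetali, S. Vempala, Simple Markov-chain algorithms for generating bipartite graphs and tournaments, Random Structures Algorithms {\bf 14} (1999), 293--308.

\bibitem{KRRS} T. Klimo\v sov\'a, C. Reiher, A. Ruci\'nski, M. \v Sileikis, Sandwiching biregular random graphs, Combin. Probab. Comput. {\bf 32} (2023), 1--44.

\bibitem{LLR} A. Lubotzky, Z. Luria, R. Rosenthal, Random Steiner systems and bounded degree coboundary expanders of every dimension, Discrete Comput. Geom. {\bf 62} (2019), 813--831.

\bibitem{OpenAI} OpenAI, Polynomial mixing of the switch chain for every graphical degree sequence, preprint (2026), github.com/openai/math.

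\bibitem{Sarid} A. Sarid, The spectral gap of random regular graphs, Random Structures Algorithms {\bf 63} (2023), 557--587.

\bibitem{Talagrand} M. Talagrand, {\it Upper and lower bounds for stochastic processes}, Springer, 2014.

\bibitem{TY} K. Tikhomirov, P. Youssef, The spectral gap of dense random regular graphs, Ann. Probab. {\bf 47} (2019), 362--419. arXiv:1610.01765.

\bibitem{Vu} V. Vu, Random discrete matrices, in {\it Horizons of combinatorics}, Bolyai Soc. Math. Stud. 17, Springer, 2008, 257--280.

\bibitem{Zhu} Y. Zhu, On the second eigenvalue of random bipartite biregular graphs, J. Theoret. Probab. {\bf 36} (2023), 1269--1303.

\end{thebibliography}
\end{document}
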